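\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FB}{\operatorname{FB}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\GFT}{\operatorname{GFT}}
\newcommand{\Rev}{\operatorname{Rev}}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gca}{\gamma_{\rm CA}}
\title{Two-Sided Combinatorial Auctions:\\ Sharp Welfare Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much welfare a two-sided combinatorial auction can guarantee
when valuations are private and independent across agents, participation is
voluntary, and no subsidy is available. For fractionally subadditive (XOS)
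buyers, the worst-case ratio of second-best to first-best welfare is exactly
$1-1/e$. If each seller owns one item, a dominant-strategy mechanism that never
runs a deficit attains this ratio, and no Bayesian mechanism guarantees more.
For constrained-additive buyers and additive sellers, the exact ratio is an
explicit constant, approximately $0.799$. For subadditive buyers it is $1/2$.
In all three cases the previous bounds were $1/2$ and the bilateral-trade ratio,
approximately $0.888$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Sellers own items and derive value from the ones they keep. Buyers derive value
from the bundles they receive, and one bundle may draw on many sellers. This is
a \emph{two-sided combinatorial auction}. The \emph{welfare} of an allocation is
the total value of all buyers and sellers. The \emph{first-best} benchmark $\FB$
is the expected welfare of the best allocation.

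Valuations are private and are drawn independently across agents from known
priors. A mechanism is Bayesian incentive compatible (BIC) if truth-telling is a
Bayes--Nash equilibrium. It is interim individually rational (IIR) if no type
expects to lose by taking part, and ex-ante weakly budget balanced (WBB) if it
pays out no more than it collects in expectation. The \emph{second-best}
benchmark $\SB$ is the largest expected welfare of a mechanism with all three
properties. One buyer and one seller suffice to make $\SB<\FB$~\cite{MS83}.

For scalar types the size of this loss is now known. Liu, Qin, and
Wang~\cite{LQW26b} show that the worst ratio $\SB/\FB$ is about $0.888$ in
bilateral trade, and their reduction~\cite{LQW26a} carries it to matching markets.
For gains from trade, the worst bilateral ratio of $1/2$~\cite{LQRW26} survives
even in multidimensional additive markets~\cite{BCWWX26}. For welfare in
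combinatorial auctions, however, the best guarantee has remained
$1/2$~\cite{DFLLR21,BK21}, and the only upper bound on $\SB/\FB$ that we know
of is the bilateral one.
\begin{quote}
What fraction of first-best welfare can a two-sided combinatorial auction
guarantee, and is it smaller than in bilateral trade?
\end{quote}
We find the exact fraction for three standard classes of buyers. The three
answers differ from one another, and all are below the bilateral ratio.

\subsection{Main Results}
A valuation is \emph{XOS} if it is a maximum of additive valuations. A seller is
\emph{unit-supply} if she owns one item. Type spaces are finite, and one agent's
values for different items may be correlated in any way.

\begin{theorem}[XOS Buyers]\label{thm:xos}
\leavevmode
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item For XOS buyers and unit-supply sellers, some mechanism has expected welfare
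at least $(1-1/e)\FB$ and, for every outcome of its coins, is dominant-strategy
truthful, ex-post individually rational, and free of deficit.
It uses only the sellers' priors.
\item For XOS buyers and sellers with submodular valuations over any number of
items, $\SB\ge(1-1/e)\FB$.
\item For every $\varepsilon>0$, some market with identically distributed XOS
buyers and unit-supply sellers has $\SB\le(1-1/e+\varepsilon)\FB$.
\end{enumerate}
\end{theorem}

Parts (i) and (iii) show that, with unit-supply sellers, the optimal factor is
the same whether incentives, participation, and the no-deficit condition are
imposed ex post or in expectation. The factor $1-1/e$ was an early guarantee for
bilateral trade~\cite{BD21} and has since been surpassed there. With XOS buyers
it cannot be surpassed.

A smaller class of buyers admits a better factor. A buyer is
\emph{constrained-additive} if she has private item values and a public
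downward-closed family of usable bundles, and values a set at its best usable
subset. Unit-demand buyers are an example. For $0<q<1$, define
\begin{equation}\label{eq:F}
 F_q(\beta)=(1-q)\int_0^1 u^{-q}(1-\beta u)^{-q}\dd u .
\end{equation}
On $[0,1]$, the function $\beta F_q(\beta)$ increases continuously from zero to
a value above one. Let $\beta_q\in(0,1)$ solve $\beta F_q(\beta)=1$, and put
$\gca=\inf_{0<q<1}\beta_q$.

\begin{theorem}[Constrained-Additive Buyers]\label{thm:ca}
Over markets with constrained-additive buyers and additive sellers, the infimum
of $\SB/\FB$ equals $\gca\simeq0.799$. The infimum is unchanged if the sellers
are unit-supply and the buyers are identically distributed.
\end{theorem}

The decimal is a numerical evaluation of the exact formula; we prove
$0.78\le\gca<0.81$. Multidimensional types therefore lower the worst-case
welfare ratio in the same additive setting in which they leave the
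gains-from-trade ratio unchanged~\cite{BCWWX26}.

\begin{theorem}[Subadditive Buyers]\label{thm:sub}
Over markets with subadditive buyers and submodular sellers, the infimum of
$\SB/\FB$ equals $1/2$. The infimum is unchanged if the sellers are unit-supply.
\end{theorem}

For unit-supply sellers, the guarantee in Theorem~\ref{thm:sub} is due to
D\"utting, Fusco, Lazos, Leonardi, and Reiffenh\"auser~\cite{DFLLR21}, who need
only one sample from each seller. The upper bound shows that full knowledge of
the priors and Bayesian incentives do not improve their factor.

\subsection{Technical Overview}
Our lower bounds follow Liu, Qin, and Wang~\cite{LQW26a} in using a budget
multiplier and seller caps, and resemble their argument in outline. They
price the budget with a multiplier and construct local rules whose guarantees
hold \emph{typewise}, that is, for each type separately. They then delete trades
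from the first-best allocation according to these rules and add the guarantees.
First best buys from a scalar seller exactly when her cost lies in an initial
interval, called a \emph{cap}~\cite{BRTW26}. Their rules use the least possible
mass of the cheapest types, which makes the rules consistent across caps.

In that argument, monotonicity in each report makes the resulting allocation
implementable. This step fails for buyers who value bundles. We therefore never
implement the allocation obtained by deleting trades. We use it only as a
feasible point of a maximization problem. For Theorem~\ref{thm:xos}(i), the
problem is the one solved by a VCG auction with reserve prices. For the other
guarantees, it is the maximization inside the dual of the mechanism-design
program. Every agent then needs only a local rule of her own, which says how
often she can be kept and at what price. A seller can be kept with probability
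$1-1/e$ at a price covered by the value of her endowment.

The three upper bounds come from one construction. Items are grouped into
\emph{shops} of many independent sellers, and a buyer can use only one shop.
Large shops look alike, so choosing among them gives no discount. Buyers' values
range over many scales, which keeps their information rents high. Finally, the
number of shops at each scale equals the expected number of buyers at that scale.
Almost every item can then be put to use, so the endowment contributes little to
first best. Each valuation class is handled by checking one scalar inequality.

\subsection{Related Work}
Table~\ref{tab:comparison} compares the results with earlier bounds.

\begin{table}[htbp]
\centering
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.28\linewidth}>{\raggedright\arraybackslash}p{.31\linewidth}>{\raggedright\arraybackslash}p{.34\linewidth}@{}}
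\toprule
Setting & Previous Results & This Paper\\
\midrule
Constrained-additive buyers, additive sellers
 & Between $1/2$~\cite{BCWWX26} and $0.888$
 & Exactly $\gca\simeq0.799$\\
\addlinespace
XOS buyers, unit-supply sellers
 & Between $1/2$~\cite{DFLLR21,BK21} and $0.888$
 & Exactly $1-1/e$; the same for submodular sellers\\
\addlinespace
Subadditive buyers, unit-supply sellers
 & Between $1/2$~\cite{DFLLR21} and $0.888$
 & Exactly $1/2$; the same for submodular sellers\\
\bottomrule
\end{tabular}
\caption{Worst-case ratios of second-best to first-best welfare. The earlier
upper bound in every row is the bilateral ratio of \cite{LQW26b}, rounded.}
\label{tab:comparison}
\end{table}

Colini-Baldeschi et al.~\cite{CGKLRT20} obtain $1/6$ of first-best welfare for
XOS buyers and unit-supply sellers, and Braun and Kesselheim~\cite{BK21} raise
this to $1/2$. Both mechanisms have dominant strategies and are \emph{strongly}
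budget balanced, meaning that payments always sum to zero. The mechanism of
Theorem~\ref{thm:xos}(i) may retain a surplus, as may that of \cite{DFLLR21}.
It combines two known parts: the random-quantile offer of Blumrosen and
Dobzinski~\cite{BD21} and the VCG auction with item reserves of
\cite{DFLLR21}. Our contribution there is the analysis across caps and the
matching upper bound.

In bilateral trade, the optimal fixed-price welfare ratio is
$0.738\ldots$~\cite{LSD26}, and mechanisms with one Bayesian agent exceed
it~\cite{DS26,Bel26}. Gains from trade are studied for matching markets in
\cite{BRTW26,BLWZ26,LQW26a}, and for a constrained-additive buyer in
\cite{CGMZ21}.

Our dual is the flow dual of Cai, Devanur, and Weinberg~\cite{CDW16}, with a
budget multiplier. Bergemann, Cai, Wang, Wu, and Xu~\cite{BCWWX26} observe that
such a dual defines Markov chains that recover true types at exponential times
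and distort the priors at a bounded rate. Lemma~\ref{lem:kernels} is a version
of their observation. Coupling the agents' clocks, as we do in
Section~\ref{sec:ca-lower}, is also their idea. We add a cutoff to the sellers'
clocks, which exploits the nonnegativity of costs and yields the sharp welfare
factors. The bound for subadditive buyers reflects the familiar holdout problem
with many sellers~\cite{MP90}.

\paragraph{Organization.}
Section~\ref{sec:model} gives the model and its dual.
Section~\ref{sec:reduction} reduces both lower and upper bounds to local
inequalities. Section~\ref{sec:xos} treats XOS and subadditive buyers, and
Section~\ref{sec:ca} treats constrained-additive buyers.
Section~\ref{sec:conclusion} lists open questions.
Appendix~\ref{app:proofs} proves two standard lemmas.

\section{Preliminaries}\label{sec:model}
Each agent $a$ has a finite type set $T_a$ and a prior $f_a$ of full support,
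viewed as a row vector. Types are independent. A type $t$ determines a
nondecreasing valuation $v_a(t,\cdot)$ with $v_a(t,\emptyset)=0$. We index buyers
by $i$, sellers by $k$, and items by $j$. Seller $k$ owns a set $M_k$ and values
only these items. Her \emph{cost} of selling $S\subseteq M_k$ is
\[
 c_k(t,S)=v_k(t,M_k)-v_k(t,M_k\setminus S)\ge0 .
\]
An allocation $X$ gives disjoint bundles $X_i$ to the buyers. We write $X_k$ for
the items sold by $k$; she keeps the rest. Utilities are quasi-linear and are
measured relative to no trade. Our guarantees also allow a public feasibility
constraint on allocations, provided that returning an item to its owner
preserves feasibility. The upper bounds use no such constraint.

Fix a first-best allocation $X^*(t)$ for each profile $t$, breaking ties in a
fixed order, and put
\[
 W_0=\E\sum_kv_k(t_k,M_k),\qquad
 B=\E\sum_iv_i(t_i,X_i^*),\qquad
 C=\E\sum_kc_k(t_k,X_k^*).
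\]
Then $\FB=B+(W_0-C)$, where $W_0-C\ge0$ is the expected value retained by the
sellers. Ratios are taken over markets with $\FB>0$.

Valuation classes enter the lower bounds through the next lemma. Parts (i) and
(ii) are well known~\cite{Fei09}.

\begin{lemma}[Random Subsets]\label{lem:sampling}
Let $S'$ be a random subset of $S$.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item If $v$ is XOS and each item is in $S'$ with probability $p$, then
$\E v(S')\ge p\,v(S)$.
\item If $v$ is subadditive and $S$ is partitioned into blocks that enter $S'$
independently with probability at least $1/2$, then $\E v(S')\ge v(S)/2$.
\item If $c$ is the cost of a submodular seller and each item is in $S'$ with
probability $p$, then $\E c(S')\le p\,c(S)$.
\end{enumerate}
\end{lemma}

For a mechanism, let $\GFT$ be its expected welfare minus $W_0$, and let $\Rev$
be its expected net revenue. For $\alpha\ge0$, let $V_\alpha$ be the maximum of
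$\GFT+\alpha\Rev$ over BIC and IIR mechanisms. A \emph{generator} on $T_a$ is a
matrix with nonnegative off-diagonal entries and zero row sums. Matrices act on
valuations and costs through the type argument, with the bundle fixed.
Inequalities between vectors are coordinatewise.

\begin{lemma}[Scores and Budget Duality]\label{lem:dual}
We have $\SB=W_0+\inf_{\alpha>0}V_\alpha$. For each $\alpha>0$, put
$q=\alpha/(1+\alpha)$. There are generators $G_a$ with $f_aG_a\le f_a$ such that
the \emph{scores} $\hat v_i=v_i-qG_iv_i$ and $\hat c_k=c_k-qG_kc_k$ satisfy
\begin{equation}\label{eq:dual}
 (1-q)V_\alpha=\E\max_X\Bigl[\sum_i\hat v_i(t_i,X_i)-\sum_k\hat c_k(t_k,X_k)\Bigr].
\end{equation}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:proofs}. The second gives a
sufficient condition for a welfare guarantee $\beta\in[0,1]$:
\begin{equation}\label{eq:target}
 V_\alpha\ge\beta B-C\ \text{ for all }\alpha>0
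 \quad\Longrightarrow\quad \SB\ge\beta B+(W_0-C)\ge\beta\FB .
\end{equation}

\section{From Local Inequalities to Markets}\label{sec:reduction}
We first compose one-agent rules into a lower bound on $V_\alpha$, and then
construct such rules. The last subsection goes in the other direction: it turns
a scalar inequality into a market with a small second best.

\subsection{Composing Local Rules}
Fix $\alpha>0$ and the generators of Lemma~\ref{lem:dual}. A \emph{local rule}
for agent $a$ with \emph{activity} $p_a\in(0,1)$ is a nonnegative matrix $A_a$
on $T_a$ whose rows sum to $p_a$ and which satisfies $f_aA_a\le f_a$.

\begin{theorem}[Composition]\label{thm:composition}
Choose a local rule for every agent. Draw a profile $s$ from the prior.
Independently of $s$ and of one another, make each agent $a$ \emph{active} with
probability $p_a$. Let $Y$ consist of those trades of $X^*(s)$ whose buyer and
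seller are both active. Then
\begin{equation}\label{eq:composition}
 (1-q)V_\alpha\ge\E\Bigl[\sum_i\frac{(A_i\hat v_i)(s_i,Y_i)}{p_i}
       -\sum_k\frac{(A_k\hat c_k)(s_k,Y_k)}{p_k}\Bigr].
\end{equation}
\end{theorem}
\begin{proof}
Draw a second profile $t$, using independent randomness for each agent. If $a$
is active, draw $t_a$ from row $s_a$ of $A_a/p_a$. Otherwise draw it from
$(f_a-f_aA_a)/(1-p_a)$, which is a probability vector. The types $t_a$ are
independent, and $t_a$ has law $f_aA_a+(f_a-f_aA_a)=f_a$.

The allocation $Y$ is feasible, so we may use it as a test point in
\eqref{eq:dual} at the profile $t$. Condition on $s$ and the active set, which
together determine $Y$. An active agent's expected score is her term in
\eqref{eq:composition}. An inactive agent has $Y_a=\emptyset$, so her score and
her term are both zero.
\end{proof}

\subsection{Constructing the Local Rules}
For $z\in(0,1]$, let $P_{a,z}=\exp(q\ln(1/z)\,G_a)$. This is a stochastic
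matrix: it runs the Markov chain with generator $G_a$ for time $q\ln(1/z)$.
We drop the index $a$ when the agent is clear.

\begin{lemma}[Typewise Bounds]\label{lem:kernels}
For every agent and every $z\in(0,1]$, we have $z^qfP_z\le f$. For every buyer,
every seller, and every $\beta\in(0,1)$,
\begin{equation}\label{eq:typewise}
 \int_0^1P_z\hat v_i\dd z=v_i,\qquad \int_{1-\beta}^1P_z\hat c_k\dd z\le c_k .
\end{equation}
\end{lemma}
\begin{proof}
Since $\frac{\mathrm d}{\mathrm dz}P_z=-(q/z)GP_z$,
\[
 \frac{\mathrm d}{\mathrm dz}\bigl(z^qfP_z\bigr)=qz^{q-1}(f-fG)P_z\ge0 .
\]
The value at $z=1$ is $f$, which proves the first claim. For any function
$\varphi$ of the type, the derivative of $zP_z\varphi$ is $P_z(\varphi-qG\varphi)$.
Hence
\[
 \int_y^1P_z(\varphi-qG\varphi)\dd z=\varphi-yP_y\varphi .
\]
For a buyer, let $y\downarrow0$. For a seller, take $y=1-\beta$ and use
$c_k\ge0$.
\end{proof}

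The relations \eqref{eq:typewise} hold at every type and every bundle. They can
therefore be applied to whichever trades first best selects.

\subsection{Markets of Shops}
Fix $q\in(0,1)$, a rational $\lambda>1$, and a nondecreasing integrable function
$d:(0,1)\to[0,\infty)$. It will be a seller's score as a function of her quantile.
Put
\begin{equation}\label{eq:mu}
 \Psi(x)=\int_0^xd(w)\dd w,\qquad \mu=\int_0^1z^{-q}\Psi(z^q)\dd z .
\end{equation}
Fix also nondecreasing functions $h_0,h_1,\ldots$ on $[0,1]$ with $h_r(0)=0$,
$h_0(1)>0$, and $H=\sup_r\lambda^{-r}h_r(1)<\infty$.

In a \emph{shop market}, the items are partitioned into shops of $n$ items each,
and every item has its own seller. Each shop $\sigma$ has a class
$m(\sigma)\in\{0,\ldots,L\}$. The buyers are identically distributed on types
$0,\ldots,L$, and type $\ell$ has valuation
\begin{equation}\label{eq:shop-value}
 v_\ell(S)=\max_{\sigma:\,m(\sigma)\le\ell}
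   \lambda^{m(\sigma)}\,h_{\ell-m(\sigma)}\bigl(|S\cap\sigma|/n\bigr).
\end{equation}

\begin{theorem}[Shop Markets]\label{thm:shops}
Suppose that $\eta\ge0$ and, for all $r\ge0$ and $x\in[0,1]$,
\begin{equation}\label{eq:shop-test}
 h_r(x)-\frac{q}{\lambda-1}\bigl(h_{r+1}(x)-h_r(x)\bigr)
 \le\Psi(x)+(1-q)\eta\lambda^r .
\end{equation}
Then for every $\varepsilon>0$ some shop market with finite independent priors has
$\SB/\FB\le(\mu+\eta)/h_0(1)+\varepsilon$.
\end{theorem}
\begin{proof}
\emph{The market.}
Define
\[
 Q(x)=\int_0^1d(xz^q)\dd z,\qquad
 K(x)=\int_0^xQ(w)\dd w=\int_0^1z^{-q}\Psi(xz^q)\dd z .
\]
The function $Q$ is nonnegative and nondecreasing, $Q(1)\le\Psi(1)/q$, and
$K(1)=\mu$. Integrating the derivative of $z\mapsto z^{1-q}\Psi(xz^q)$ over
$(0,1)$ gives
\begin{equation}\label{eq:seller-identity}
 (1-q)K(x)+qxQ(x)=\Psi(x).
\end{equation}

There are $N$ buyers, with $\Pr[\text{type}\ge\ell]=\lambda^{-\ell}$ for
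$0\le\ell\le L$. Let $\pi_\ell$ be the probability of type $\ell$, and put
\[
 \Lambda=\sum_\ell\pi_\ell\lambda^\ell=1+L(1-1/\lambda).
\]
There are $N\pi_m$ shops of class $m$, where $N$ is chosen to make these numbers
integers. Each item $j$ has an independent uniform quantile $w_j\in(0,1)$. If its
shop has class $m$, its seller's cost is $(\lambda^m/n)Q(\lceil Dw_j\rceil/D)$,
where $D$ is a large integer. The endowment therefore satisfies
\begin{equation}\label{eq:endowment}
 W_0\le N\Lambda\bigl(\mu+Q(1)/D\bigr).
\end{equation}

Fix any BIC, IIR, ex-ante WBB mechanism, and let $U_a$ be agent $a$'s expected
utility. Budget balance says $\sum_aU_a\le\GFT$, so
\begin{equation}\label{eq:weak-dual}
 (1-q)\GFT\le\GFT-q\sum_aU_a .
\end{equation}

\emph{Buyers' rents.}
Type $\ell+1$ may report $\ell$. Its interim utility thus exceeds that of type
$\ell$ by at least $\E[v_{\ell+1}(X_i)-v_\ell(X_i)\mid t_i=\ell]$. Type zero has
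nonnegative utility, and $\lambda^{-\ell-1}/\pi_\ell=1/(\lambda-1)$ for $\ell<L$.
Summing these increments shows that buyer $i$'s expected value minus $qU_i$ is at
most $\E\,\psi_{t_i}(X_i)$, where
\[
 \psi_\ell=v_\ell-\frac q{\lambda-1}(v_{\ell+1}-v_\ell)\quad(\ell<L),
 \qquad\psi_L=v_L .
\]

\emph{Sellers' rents.}
Consider one seller and measure money in units of $\lambda^m/n$. Let
$Q_b=Q(b/D)$, let $y_b$ be her interim sale probability when
$\lceil Dw_j\rceil=b$, and put $y_{D+1}=0$. BIC makes $y_b$ nonincreasing. The
constraints against reporting the next higher cost, together with IIR at the
highest cost, show that her interim receipt in cell $b$ is at least
\[
 Q_by_b+\sum_{b'>b}(Q_{b'}-Q_{b'-1})y_{b'}=\sum_{b'\ge b}Q_{b'}(y_{b'}-y_{b'+1}).
\]
Her expected receipt is thus at least $\sum_b(y_b-y_{b+1})(b/D)Q_b$. Her expected
cost is at least $\sum_b(y_b-y_{b+1})K(b/D)$. Expected cost plus $q$ times utility
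equals $1-q$ times cost plus $q$ times receipt. By \eqref{eq:seller-identity}, it
is at least
\[
 \sum_b(y_b-y_{b+1})\Psi(b/D)=\E\bigl[d(w_j)\1\{j\text{ is sold}\}\bigr].
\]
Writing $m(j)$ for the class of item $j$, we obtain from \eqref{eq:weak-dual}
\begin{equation}\label{eq:shop-bound}
 (1-q)\GFT\le\sum_i\E\Bigl[\psi_{t_i}(X_i)
   -\sum_{j\in X_i}\frac{\lambda^{m(j)}}n\,d(w_j)\Bigr].
\end{equation}

\emph{Large shops look alike.}
Let $d_\sigma$ be the empirical quantile function of the $n$ scores $d(w_j)$ in
shop $\sigma$, and let $\Delta=\max_\sigma\int_0^1|d_\sigma-d|$. Any $xn$ items
of one shop have scores summing to at least $n(\Psi(x)-\Delta)$. The integral
$\int_0^1|d_\sigma-d|$ equals the $L^1$ distance between the empirical and true
tail functions of the score. At each point, the expected distance between these
functions tends to zero and is at most twice the true tail, which is integrable.
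By dominated convergence, $\E\Delta\to0$ as $n\to\infty$ with $N$ and $L$ fixed.

Now consider a buyer of type $\ell<L$ in \eqref{eq:shop-bound}. Let $\sigma$
attain the maximum defining $v_\ell(X_i)$, with class $m$ and fraction
$x=|X_i\cap\sigma|/n$. Type $\ell+1$ can use the same shop, so
$v_{\ell+1}(X_i)\ge\lambda^mh_{\ell+1-m}(x)$. By \eqref{eq:shop-test},
\[
 \psi_\ell(X_i)\le\lambda^m\Psi(x)+(1-q)\eta\lambda^\ell .
\]
All item scores are nonnegative, and the items in $X_i\cap\sigma$ subtract at
least $\lambda^m(\Psi(x)-\Delta)$. Her term is therefore at most
$(1-q)\eta\lambda^\ell+\lambda^L\Delta$. A buyer of type $L$ contributes at most
$H\lambda^L$, and that type has probability $\lambda^{-L}$. Together with
\eqref{eq:endowment}, this gives
\begin{equation}\label{eq:shop-SB}
 \frac{\SB}{N\Lambda}\le\mu+\eta+\frac{Q(1)}D
     +\frac{H+\lambda^L\E\Delta}{(1-q)\Lambda}.
\end{equation}

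\emph{First best.}
Let $N_\ell$ be the number of buyers of type $\ell$. Giving such buyers whole
shops of class $\ell$, while shops last, yields
\[
 \FB\ge h_0(1)\sum_\ell\lambda^\ell\,\E\min\{N_\ell,N\pi_\ell\}.
\]
The right side does not depend on $n$ or $D$. By the law of large numbers, its
ratio to $N\Lambda$ tends to $h_0(1)$ as $N\to\infty$. To finish, take $L$ large,
then $N$, and then $n$ and $D$, so that all error terms in \eqref{eq:shop-SB} are
small.
\end{proof}

\section{Sharp Bounds for XOS and Subadditive Buyers}\label{sec:xos}
Throughout this section $\beta=1-1/e$, so that $\int_{1-\beta}^1\mathrm dz/z=1$.
We give the dominant-strategy mechanism, extend the guarantee to sellers with
many items, and then construct tight instances.

\subsection{A Dominant-Strategy Mechanism}
Let the sellers be unit-supply, and identify each with her item $j$. Let
$Q_j(w)=\min\{p:\Pr[c_j\le p]\ge w\}$ be the quantile function of her cost $c_j$.
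The function $K_j(x)=\int_0^xQ_j(w)\dd w$ is convex and nonnegative, and
$K_j(1)=\E c_j$. The mechanism has three steps.
\begin{enumerate}[itemsep=2pt]
\item Independently for each $j$, draw $z_j\in[1-\beta,1]$ with density $1/z$,
and set the price $p_j=Q_j(z_j)$. Item $j$ is \emph{available} if its reported
cost is below $p_j$, and unavailable if it is above. A tie is resolved by an
independent coin, biased so that a truthful seller is available with probability
$z_j$. This is possible because $\Pr[c_j<p_j]\le z_j\le\Pr[c_j\le p_j]$.
\item Write $p(S)=\sum_{j\in S}p_j$. Among allocations of the available items,
choose $X$ to maximize $\sum_i\bigl(v_i(X_i)-p(X_i)\bigr)$.
\item Pay $p_j$ to the seller of each sold item $j$. Charge buyer $i$ the amount
$p(X_i)$ plus her VCG (Clarke) payment for the net valuations $v-p$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:xos}(i)]
Fix the coins. A seller's report determines only whether her item is available
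at the price $p_j$, so truth-telling is dominant and never hurts her. The buyers
face a VCG auction in net valuations, which is truthful and individually
rational because the empty bundle has net value zero. Clarke payments are
nonnegative, so there is no deficit.

For welfare, fix the buyers' valuations. An available item has $c_j\le p_j$.
Hence, for every feasible allocation $Y$ of available items, the mechanism's
welfare is at least
\begin{equation}\label{eq:vcg-test}
 \sum_jc_j+\sum_i\bigl(v_i(Y_i)-p(Y_i)\bigr).
\end{equation}

We construct $Y$ from the prices. On the event that $j$ is available, $z_j$ has
density $z\cdot(1/z)=1$ on $[1-\beta,1]$. Thus $j$ is available with probability
$\beta$, and conditional on this event $w_j=(z_j-1+\beta)/\beta$ is uniform on
$(0,1)$. For an unavailable item, draw a fresh uniform $w_j$. The $w_j$ are then
independent uniforms, independent of the set of available items. The artificial
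costs $Q_j(w_j)$ have the same joint law as the true costs. Let $X^*$ be first
best for these artificial costs, and let $Y$ be its restriction to the available
items. By Lemma~\ref{lem:sampling}(i),
\begin{equation}\label{eq:vcg-value}
 \E\sum_iv_i(Y_i)\ge\beta\,\E\sum_iv_i(X_i^*).
\end{equation}

Now fix an item $j$ and all $w_{j'}$ with $j'\ne j$. If first best sells $j$ at
some cost, it also sells $j$ at every lower cost. So $X^*$ sells $j$ exactly when
$w_j$ lies in a cap $(0,\kappa)$, up to the endpoint. The expected price paid for
$j$ in $Y$ is
\[
 \beta\int_0^\kappa Q_j(1-\beta+\beta w)\dd w
 \le K_j(1-\beta+\beta\kappa)
 \le(1-\beta)K_j(1)+\beta K_j(\kappa),
\]
where the last step is convexity. Subtracting this from $\E c_j=K_j(1)$ leaves at
least $\beta\bigl(K_j(1)-K_j(\kappa)\bigr)$. This is $\beta$ times the expected
value that seller $j$ retains in $X^*$. Average over the other $w_{j'}$, sum over
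$j$, and add \eqref{eq:vcg-value}. The expectation of \eqref{eq:vcg-test} is then
at least $\beta$ times the expected first-best welfare for the fixed buyers.
\end{proof}

For the cap $\kappa$, the test allocation uses the cheapest accepted offers, of
total mass $\beta\kappa$. These sets grow with the cap, as in the least-mass
construction of \cite{LQW26a}, so one price distribution serves every cap.

\subsection{Sellers with Many Items}
For multidimensional sellers, the local rules of Section~\ref{sec:reduction}
take the place of the random offers.

\begin{proof}[Proof of Theorem~\ref{thm:xos}(ii) and the guarantee in Theorem~\ref{thm:sub}]
Fix $\alpha>0$ and define
\[
 A_i=(1-q)\int_0^1P_{i,z}\dd z,\qquad A_k=\int_{1-\beta}^1P_{k,z}\dd z .
\]
Their row sums are $1-q$ and $\beta$. They are local rules by
Lemma~\ref{lem:kernels}, because $(1-q)\int_0^1z^{-q}\dd z=1$ and
$\int_{1-\beta}^1z^{-q}\dd z\le1$. The same lemma gives
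$A_i\hat v_i=(1-q)v_i$ and $A_k\hat c_k\le c_k$. By
Theorem~\ref{thm:composition},
\begin{equation}\label{eq:many-items}
 (1-q)V_\alpha\ge\E\sum_iv_i(s_i,Y_i)-\frac1\beta\,\E\sum_kc_k(s_k,Y_k).
\end{equation}

Condition on $s$. Seller $k$ is active with probability $\beta$, and in that case
each item of $X_k^*$ is sold with probability $1-q$. By
Lemma~\ref{lem:sampling}(iii), the subtracted term is at most $(1-q)C$.
Buyer $i$ is active with probability $1-q$, and in that case she keeps the part
of $X_i^*$ owned by active sellers. By Lemma~\ref{lem:sampling}(i) and (ii), the
first term is at least $(1-q)\beta B$ for XOS buyers and $(1-q)B/2$ for
subadditive buyers. Divide \eqref{eq:many-items} by $1-q$ and apply
\eqref{eq:target}.
\end{proof}

\subsection{Tight Instances}
In both instances, a buyer's value has two parts. The first is obtained from any
one usable item and yields almost no revenue. The second grows with the fraction
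of a shop that she receives, at the same rate as the sellers' total score.

\begin{proof}[Proof of Theorem~\ref{thm:xos}(iii)]
Take $\lambda=2$, $\theta=1/e$, and $d(w)=\1\{w>\theta\}$, so that
$\Psi(x)=(x-\theta)_+$. Let
\[
 h_r(x)=\theta\lambda^r\1\{x>0\}+(x-\theta)_+ .
\]
The left side of \eqref{eq:shop-test} equals
$(1-q)\theta\lambda^r\1\{x>0\}+\Psi(x)$. Thus \eqref{eq:shop-test} holds with
$\eta=\theta$, and $h_0(1)=1$.

We check that the valuations are XOS. The ratio $h_r(x)/x$ is
$\theta\lambda^r/x$ for $x\le\theta$ and $1+\theta(\lambda^r-1)/x$ for
$x\ge\theta$, so it is nonincreasing. For each nonempty $T\subseteq\sigma$,
consider the additive valuation that gives each item of $T$ the value
$h_r(|T|/n)/|T|$. Its value on a set $S$ is at most
$h_r(|S\cap T|/n)\le h_r(|S\cap\sigma|/n)$, with equality for $T=S\cap\sigma$.
Hence $S\mapsto h_r(|S\cap\sigma|/n)$ is XOS, and so is the maximum
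\eqref{eq:shop-value}.

As $q\uparrow1$,
\[
 \mu=\int_0^1(1-\theta z^{-q})_+\dd z\ \longrightarrow\
 \int_\theta^1\Bigl(1-\frac\theta z\Bigr)\dd z=1-\frac2e .
\]
The bound $\mu+\theta$ from Theorem~\ref{thm:shops} therefore tends to $1-1/e$.
\end{proof}

\begin{proof}[Completion of Theorem~\ref{thm:sub}]
Take $\lambda=2$, $q=1/2$, $\theta\in(0,1)$, and
$d(w)=\1\{w>\theta\}/(1-\theta)$. Then $\Psi(x)\le x$ and $\Psi(1)=1$. Let
$h_r(x)=\lambda^r\1\{x>0\}+\Psi(x)$. As before, \eqref{eq:shop-test} holds, now
with $\eta=1$ and $h_0(1)=2$. The positive values of $h_r$ lie in
$[\lambda^r,2\lambda^r]$, so $S\mapsto h_r(|S\cap\sigma|/n)$ is subadditive.
A maximum of subadditive functions is subadditive. Finally,
$\mu\le1-\theta^2\to0$ as $\theta\uparrow1$, so the bound $(\mu+1)/2$ tends
to $1/2$.
\end{proof}

\section{Sharp Bounds for Constrained-Additive Buyers}\label{sec:ca}
On a usable bundle, every type of a constrained-additive buyer is additive, and
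so is her score. This lets us account for each trade separately and coordinate
the rules of the two sides. We keep the sellers most often when the buyers are
kept least often.

\subsection{The Lower Bound}\label{sec:ca-lower}
\begin{proof}[Proof of the guarantee in Theorem~\ref{thm:ca}]
Put $\beta=\gca$, which is positive by Section~\ref{sec:constant}, and fix
$\alpha>0$. Returning unused items cannot lower welfare, so we may choose $X^*$
to give each buyer a usable bundle. Write $\hat v_{ij}$ for buyer $i$'s score on
item $j$, and $\hat c_j$ for the score of its owner $k(j)$.

For $u\in(0,1)$, put $z=1-\beta u$. By Lemma~\ref{lem:kernels}, the matrices
$A_i=u^qP_{i,u}$ and $A_k=z^qP_{k,z}$ are local rules with activities $u^q$ and
$z^q$. Each first-best trade is kept with probability $u^qz^q$, and all scores in
\eqref{eq:composition} are additive over the kept items. Hence
\[
 (1-q)V_\alpha\,u^{-q}(1-\beta u)^{-q}\ge
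 \E\sum_i\sum_{j\in X_i^*(s)}
 \Bigl[(P_u\hat v_{ij})(s_i)-(P_{1-\beta u}\hat c_j)(s_{k(j)})\Bigr].
\]
Multiply by $\beta$ and integrate over $u\in(0,1)$. The left side becomes
$\beta F_q(\beta)V_\alpha$. By \eqref{eq:typewise}, the buyer terms give
$\beta B$. After the substitution $z=1-\beta u$, the seller terms give at most
$C$. Since $V_\alpha\ge0$ and $\beta F_q(\beta)\le1$, we conclude that
$V_\alpha\ge\beta B-C$. Now apply \eqref{eq:target}.
\end{proof}

\subsection{Tight Instances}
We choose the sellers' scores so that the pairing of $u$ with $1-\beta u$ cannot
be improved.

\begin{proof}[Completion of Theorem~\ref{thm:ca}]
Fix $q\in(0,1)$ and put $\beta=\beta_q$. The function $x(u)=(1-\beta u)^q$ maps
$(0,1]$ decreasingly onto $[x_0,1)$, where $x_0=(1-\beta)^q$. Let $u(x)$ be its
inverse. Define $\Psi=0$ on $[0,x_0]$ and
\[
 \Psi(x)=x\int_{x_0}^x\frac{u(w)^{-q}}{w^2}\dd w\qquad(x_0\le x\le1).
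\]
Near $w=1$, the quantity $u(w)$ has order $1-w$, so $\Psi(1)$ is finite. Let $d$
be the right derivative of $\Psi$. On $[x_0,1)$,
\begin{equation}\label{eq:tangent}
 x\,d(x)-\Psi(x)=u(x)^{-q}.
\end{equation}
The right side increases with $x$, and the left side has derivative $x\,d'(x)$.
Also, $d$ jumps from zero to $1/x_0$ at $x_0$. Thus $d$ is nonnegative,
nondecreasing, and integrable, and $\Psi$ is convex.

For $y\ge1$, put $\Theta(y)=d\bigl(x(y^{-1/q})\bigr)$, a continuous nonnegative
function. By \eqref{eq:tangent}, the line $x\mapsto\Theta(y)x-y$ is tangent to
$\Psi$. Hence
\begin{equation}\label{eq:support}
 \Theta(y)\,x\le\Psi(x)+y\qquad(0\le x\le1).
\end{equation}

For rational $\lambda>1$, put $\rho=q/(q+\lambda-1)$, and let $J$ be a
nonnegative integer with $\Pr[J\ge r]=\rho^r$. Then $\rho\lambda<1$ and
$\E\lambda^J=1/(1-q)$. Define
\[
 b_r=\E\,\Theta(\lambda^{r+J}),\qquad h_r(x)=b_rx .
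\]
Taking $x=1$ in \eqref{eq:support} gives $b_r\le\Psi(1)+\lambda^r/(1-q)$, so
$H<\infty$. The valuations \eqref{eq:shop-value} are constrained-additive: the
usable bundles are the subsets of a single shop, and type $\ell$ values an item
of class $m$ at $\lambda^mb_{\ell-m}/n$ if $m\le\ell$ and at zero otherwise.

Conditioning on whether $J=0$ gives $b_r=(1-\rho)\Theta(\lambda^r)+\rho b_{r+1}$.
Since $\rho/(1-\rho)=q/(\lambda-1)$, this reads
\[
 b_r-\frac q{\lambda-1}(b_{r+1}-b_r)=\Theta(\lambda^r).
\]
By \eqref{eq:support}, condition \eqref{eq:shop-test} holds with $\eta=1/(1-q)$.

It remains to estimate $h_0(1)=b_0$. As $\lambda\downarrow1$, the variable
$\rho^J$ converges in distribution to a uniform variable $U$, and
$\ln\lambda/\ln\rho\to-q$. So $\lambda^J$ converges in distribution to $U^{-q}$.
Fatou's lemma and \eqref{eq:tangent} give
\[
 \liminf_{\lambda\downarrow1}b_0\ge\int_0^1d(x(u))\dd u
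 =\int_0^1\frac{\Psi(x(u))}{x(u)}\dd u+\int_0^1\frac{u^{-q}}{x(u)}\dd u .
\]
The substitution $z=1-\beta u$ in \eqref{eq:mu} shows that the first integral is
$\mu/\beta$, since $\Psi(z^q)=0$ for $z\le1-\beta$. The second is
$F_q(\beta)/(1-q)=\eta/\beta$. Theorem~\ref{thm:shops} therefore gives markets
with $\SB/\FB\le\beta_q+\varepsilon$ for every $\varepsilon>0$. Take the infimum
over $q$.
\end{proof}

\subsection{The Resulting Constant}\label{sec:constant}
Expanding \eqref{eq:F} gives
\[
 F_q(\beta)=1+\sum_{r\ge1}\xi_r\beta^r,\qquad
 \xi_r=\frac{1-q}{r+1-q}\cdot\frac{q(q+1)\cdots(q+r-1)}{r!}.
\]
Here $\xi_1=q(1-q)/(2-q)\le3-2\sqrt2$, and
\[
 \frac{(r+1)\xi_{r+1}}{r\xi_r}=\frac{(r+q)(r+1-q)}{r(r+2-q)}\le1 .
\]
Thus $F_q(\beta)\le1+(3-2\sqrt2)\ln\frac1{1-\beta}$ for all $q$. At $\beta=0.78$
this is below $1.26$, so $\beta F_q(\beta)<1$ and $\gca\ge0.78$. In the other
direction, $\beta F_{1/2}(\beta)=\sqrt\beta\arcsin\sqrt\beta$ exceeds one at
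$\beta=0.81$, so $\gca<0.81$. Summing the series numerically gives
$\gca\simeq0.799$, with $q$ near $0.62$. No proof depends on these last two
decimals.

\section{Conclusion}\label{sec:conclusion}
As buyers move from scalar types to constrained-additive, XOS, and subadditive
valuations, the worst-case welfare ratio falls from about $0.888$ to $\gca$,
$1-1/e$, and $1/2$. Unit-supply sellers already cause the full loss in each
class. Since types are independent, the second-best guarantees also hold with
strong budget balance, by the standard conversion of transfers~\cite{BN09}.
That conversion preserves BIC and IIR, but not dominant strategies.

Three questions remain. First, the ratio for submodular buyers is at least
$1-1/e$, and the ratio for unit-demand buyers facing additive sellers is at least
$\gca$. We do not know either exact value, because a maximum over shops is not
submodular. Second, for XOS buyers and unit-supply sellers, the best factor with
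both dominant strategies and strong budget balance now lies between
$1/2$~\cite{BK21} and $1-1/e$. Third, our mechanisms optimize exactly over
allocations, and we make no claim about their running time. It would be useful
to know how much of each guarantee a polynomial-time mechanism can retain.

\paragraph{AI Disclosure.}
An AI system developed the proofs and wrote this paper. The arguments have not
been machine-checked.

\appendix
\section{Random Subsets and Budget Duality}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
For (i), choose an additive function that lies below $v$ and equals $v$ on $S$,
and take its expectation on $S'$.

For (ii), monotonicity lets us assume that every block enters with probability
exactly $1/2$. Then $S'$ and $S\setminus S'$ have the same law, and
$v(S)\le v(S')+v(S\setminus S')$.

For (iii), let $v$ be the seller's valuation and $M$ her items. Order $S$, and
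let $\delta_j$ be the marginal value of $j$ when added to $M\setminus S$ together
with the earlier items of $S$. Then $\sum_{j\in S}\delta_j=c(S)$. By
submodularity,
$v(M\setminus S')\ge v(M\setminus S)+\sum_{j\in S\setminus S'}\delta_j$.
Hence $c(S')\le\sum_{j\in S'}\delta_j$, whose expectation is $p\,c(S)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Put $g_i=v_i$ for buyers and $g_k=-c_k$ for sellers. Describe a mechanism by a
distribution over allocations at each profile and by its interim utilities
$U_a(t)$. Any such description is realized by charging report $t$ the amount
$\E[g_a(t,X_a)\mid t_a=t]-U_a(t)$. IIR says $U_a\ge0$. By independence, BIC says
\begin{equation}\label{eq:bic}
 U_a(t')-U_a(t)-\E\bigl[g_a(t',X_a)-g_a(t,X_a)\mid t_a=t\bigr]\ge0
 \qquad(t\ne t').
\end{equation}
Moreover, $\GFT=\E\sum_ag_a(t_a,X_a)$ and $\Rev=\GFT-\sum_af_aU_a$.

Thus $\SB-W_0$ is the value of a feasible, bounded linear program. Dualizing the
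single constraint $\Rev\ge0$ gives $\SB-W_0=\min_{\alpha\ge0}V_\alpha$. The
function $V_\alpha$ is finite, because $\Rev\le\GFT$. It is the value of a linear
program whose objective is affine in $\alpha$, so it is piecewise linear and
continuous on $[0,\infty)$. We may therefore take the infimum over $\alpha>0$.

Fix $\alpha>0$ and dualize \eqref{eq:bic} in the program for $V_\alpha$. Write
the optimal multipliers as $\alpha f_a(t)G_a(t,t')\ge0$, and choose the diagonal
of $G_a$ to make its rows sum to zero. By strong duality, $V_\alpha$ is the
maximum of
\[
 (1+\alpha)\,\E\sum_a(g_a-qG_ag_a)(t_a,X_a)+\alpha\sum_a(f_aG_a-f_a)U_a
\]
over all allocation rules and all $U_a\ge0$. This maximum is finite, so
$f_aG_a\le f_a$ and the second sum is maximized at $U=0$. The first sum is
maximized separately at each profile. Since $1+\alpha=1/(1-q)$, this is
\eqref{eq:dual}.
\end{proof}

\end{document}
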